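# Nonlinear superposition of BGK waves: quasi-periodic Vlasov–Poisson solutions near every homogeneous equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any finite number of small plasma waves, with prescribed wave numbers and Diophantine frequencies, can be superposed into an exact solution of the one-dimensional Vlasov–Poisson system. The distribution function is Lipschitz and the field is smooth. The solution stays for all time in any prescribed $W^{s,p}$ neighbourhood, $s<1+1/p$, of any homogeneous equilibrium. In particular, there are standing waves and invariant tori of every finite dimension arbitrarily close to the Maxwellian in $H^s$ for $s<3/2$. The threshold $3/2$ is sharp.

## 1. Introduction

On $\mathbb T\times\mathbb R$, with $\mathbb T=\mathbb R/2\pi\mathbb Z$, consider

$$
\partial_tf+v\,\partial_xf+E\,\partial_vf=0,\qquad \partial_xE=\int f\,dv-1,\qquad \int_{\mathbb T}E\,dx=0. \tag{1}
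$$

Here $E$ is the force on the electrons. Other spatial periods reduce to this one by scaling.

### Previous results

Near a Penrose-stable equilibrium, the field of a small analytic or suitably Gevrey perturbation decays [MV]. There are also undamped travelling waves, the BGK waves [BGK]. Lin and Zeng [LZ] constructed them in every $W^{s,p}$ neighbourhood, $s<1+1/p$, of any homogeneous equilibrium. They also proved that, for $s>3/2$, a solution that stays $H^s$-close to a Penrose-stable equilibrium for all $t\in\mathbb R$ has $E\equiv0$.

Simulations of nonlinear Landau damping often end in a state with several waves of different speeds [M, BCP]. Buchanan and Dorning [BD] proposed a *nonlinear superposition principle*: small BGK waves should combine into time-periodic or quasi-periodic solutions. Their construction is formal, as noted in [LZ]. The difficulty is that particle motion in two or more waves is in general not integrable, and the resonant velocities are dense.

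The first rigorous quasi-periodic solutions of (1) were obtained recently by Franzoi and Roulley [FR]. They are electron layers: multiples of the indicator function of a nearly flat strip, whose mean width lies in a Cantor set. They are linearly stable, but they are discontinuous and cannot approximate a Maxwellian. The wave numbers in [FR] must be distinct, which excludes standing waves. To my knowledge, no continuous multi-wave solution of (1) was known.

### The result

Fix $N\ge2$, positive integers $k_1,\dots,k_N$ (not necessarily distinct), and $\omega\in\mathbb R^N$ such that, for some $\gamma_0,\tau_0>0$,

$$
|\omega\cdot n|\ge\gamma_0|n|^{-\tau_0}\quad\text{for all } n\in\mathbb Z^N\setminus\{0\}\text{ with }k\cdot n=0. \tag{2}
$$

Almost every $\omega$ satisfies (2). The condition implies that the phase velocities $c_j=\omega_j/k_j$ are distinct. For $N=2$ it is equivalent to $c_1\ne c_2$.

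Write $\|g\|_*=\|g\|_{W^{s,p}}+\|(1+v^2)g\|_{L^1}$, with norms taken on $\mathbb T\times\mathbb R$.

**Theorem 1.** Let $1<p<\infty$ and $0\le s<1+1/p$. Let $f_0\in W^{s,p}(\mathbb R)$ satisfy $f_0\ge0$, $\int f_0=1$ and $\int v^2f_0<\infty$. Let $k,\omega$ be as above, let $a_1,\dots,a_N$ be nonzero real numbers, and let $\epsilon_*>0$.

For every sufficiently small $\varepsilon>0$, system (1) has a solution

$$f=\mathbf f(kx-\omega t,v),\qquad E=\mathbf E(kx-\omega t)$$

with the following properties.

1. $\mathbf f$ is nonnegative, Lipschitz and compactly supported on $\mathbb T^N\times\mathbb R$, and $\mathbf E\in C^\infty(\mathbb T^N)$.
2. $\mathbf E(\theta)=\varepsilon\sum_{j=1}^N a_j\sin\theta_j+O(\varepsilon^2)$ in every $C^r$ norm.
3. $\sup_{t\in\mathbb R}\|f(t)-f_0\|_*<\epsilon_*$.

These solutions are not travelling waves, because the $c_j$ are distinct. The choice $N=2$, $k_1=k_2$, $\omega_1=-\omega_2\neq0$, $a_1=a_2$ gives standing waves of any prescribed time period. Rationally independent $\omega_j$ give invariant tori of dimension $N$. By [LZ, Theorem 3], the conclusion fails for the Maxwellian when $p=2$ and $s>3/2$.

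I make no claim about stability, or about solutions with $f\in C^1$.

### Method

The starting point is the construction of smooth rotating SQG vortices by Castro, Córdoba and Gómez-Serrano [CCG]. They write the transported scalar as a continuous superposition of patches and take its level curves as unknowns. They then bifurcate at a speed different from that of every level curve carrying weight.

With several waves, the same non-resonance requirement forces the weight onto a Cantor set, and the level sets become KAM tori. Profiles that are flat across all resonances go back to Grad's discussion of toroidal equilibria [G]. Three further steps make the construction self-consistent.

- We design the weight so that the dielectric function stays away from zero on all Fourier modes except slow modulations of the $N$ chosen waves (§3).
- We show that integration over the level sets removes their loss of derivatives (§5). This is in the spirit of velocity averaging [GLPS].
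- We use translation invariance to handle the remaining small divisors (§6). This is a nonlocal form of automatic reducibility in KAM theory [LGJV].

## 2. Notation and the Nash–Moser theorems

For functions of $\theta=kx-\omega t\in\mathbb T^N$, put

$$\partial_x=k\cdot\nabla,\qquad \partial_t=-\omega\cdot\nabla,\qquad D_c=\partial_t+c\,\partial_x,\qquad \partial_j=\partial/\partial\theta_j .$$

We write $\|\cdot\|_r$ for the $H^r(\mathbb T^N)$ norm, $(\cdot,\cdot)$ for the normalized $L^2$ product, and $[h]$ for the mean of $h$. Set

$$\kappa_n=k\cdot n,\qquad \Lambda=\{n:\kappa_n\ne0\},\qquad \sigma_n=\omega\cdot n/\kappa_n\quad(n\in\Lambda).$$

Let $\Pi$ be the Fourier projection onto $\Lambda$, and let $\mathcal E=\Pi C^\infty(\mathbb T^N)$. The $x$-average of $h$ is $\langle h\rangle=h-\Pi h$. We call $\alpha$ a *function of time* if $\alpha=\langle\alpha\rangle$.

The Fourier multipliers $\partial_x^{-1}$, $D_c^{-1}$ and $\partial_t^{-1}$ are defined to be zero on the kernels of $\partial_x$, $D_c$ and $\partial_t$. We apply $\partial_t^{-1}$ only to functions of time, where (2) controls it. On the real line, put

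$$\mathcal Hg(\sigma)=\mathrm{p.v.}\!\int \frac{g(c)}{c-\sigma}\,dc .$$

We use Hamilton's tame category [H]. A continuous map is *tame* if locally $\|\mathcal P(y)\|_r\le C_r(1+\|y\|_{r+d})$ for a fixed $d$. It is *smooth tame* if it is smooth and it and all its derivatives are tame. Products, reciprocals, composition and inversion of diffeomorphisms are smooth tame [H, II.2]. We use two theorems on tame Fréchet spaces.

**(NM1)** [H, III.1.1.1]. Suppose $\mathcal P$ is smooth tame and $D\mathcal P(y)$ is invertible on an open set, with a smooth tame family of inverses. Then $\mathcal P$ is locally invertible, and its local inverses are smooth tame.

**(NM2)** [H, III.3.3.1]. Suppose $\mathcal A(\varepsilon,y)$ is smooth tame and $\mathcal A(0,y_0)=0$. Suppose that near $(0,y_0)$ there are smooth tame families of linear maps $\mathcal V$ and bilinear maps $\mathcal Q$ with

$$D_y\mathcal A\;\mathcal Vg=g+\mathcal Q\{\mathcal A,g\}.$$

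Then there is a smooth curve $y(\varepsilon)$ with $y(0)=y_0$ and $\mathcal A(\varepsilon,y(\varepsilon))=0$ for all small $\varepsilon$.

By approximation, we may assume that $f_0\in C_c^\infty$ and that $f_0(c_j)>0$ for all $j$. We may then increase $s$, so we also assume $s>1$.

## 3. The profile

**Proposition 2.** There exist $\delta,\gamma,\tau>0$, a perfect compact set $K\subset\mathbb R$, and compactly supported Lipschitz functions $F_\lambda\in W^{s,p}(\mathbb R)$, affine in $\lambda=(\lambda_0,\dots,\lambda_N)$, with the following properties. Put

$$I_j=\{\sigma:|k_j\sigma-\omega_j|<\delta\},\qquad I=\bigcup_jI_j,\qquad G_\lambda=\mathcal HF_\lambda' .$$

**(a)** The sets $K,I_1,\dots,I_N$ are disjoint, and $F'_\lambda=0$ a.e. outside $K$. Moreover $|\kappa_nc-\omega\cdot n|\ge\gamma|n|^{-\tau}$ for $c\in K$ and $n\ne0$.

**(b)** $\|F_0-f_0\|_*<\epsilon_*/2$, and $F_\lambda\ge0$ for small $\lambda$.

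**(c)** $\int F_\lambda=1+\lambda_0$, and $G_\lambda(c_j)=k_j^2(1-\lambda_j)$ for $1\le j\le N$.

**(d)** $\sup_{n\in\Lambda}|G_\lambda(\sigma_n)|<\infty$, and $|G_0(\sigma_n)|\le\frac12$ whenever $\sigma_n\notin I$.

**(e)** On $I_j$, the function $G_0$ has bounded $C^2$ norm, $|G_0-k_j^2|\le\frac12$, and $\inf|G_0'|>0$.

*Proof.* Fix even functions $\chi_0,\chi_1\in C_c^\infty(-1,1)$ with $0\le\chi_0\le1$, with $\chi_0=1$ and $\chi_1=0$ near $0$, and with $\int\chi_1(v)v^{-2}dv=1$.

**Step 1: a smooth profile.** This step uses the small-scale modification of [LZ]. Choose a closed interval $I_*\subset\{f_0>0\}$ containing no $c_j$. Choose $\ell$ so that $\operatorname{supp}f_0\subset(2-\ell,\ell-2)$ and $|\mathcal Hf_0'|\le\frac18$ for $|\sigma|\ge \ell-1$. For each $j$, add to $f_0$ the function

$$-\chi_0\Big(\frac{v-c_j}{\varrho}\Big)\big(f_0(v)-f_0(c_j)\big)+\varrho\, t_j\,\chi_1\Big(\frac{v-c_j}{\varrho}\Big).$$

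For bounded $t_j$, this has the form $\varrho\, g((v-c_j)/\varrho)$ with $g$ bounded in $C_c^\infty$. Its $\|\cdot\|_*$ norm is therefore $O(\varrho^{1+1/p-s})$. It changes $\mathcal Hf_0'(c_j)$ by $t_j$ plus a bounded quantity independent of $t_j$. It changes $\mathcal Hf_0'(c_i)$, $i\neq j$, by $O(\varrho^2)$. So we can choose bounded $t_j$ for which the new values are $k_j^2+O(\varrho^2)$.

Next add a small positive multiple of a smooth bump that equals $1$ on $[-\ell,\ell]$ and is monotone on each side. Finally, the functionals

$$\int g,\qquad \int \frac{g}{(v-c_j)^{2}},\qquad \int \frac{g}{(v-c_j)^{3}}\qquad(1\le j\le N)$$

are linearly independent on $C_c^\infty(I_*)$, so a small correction there adjusts their values freely.

We obtain $F_*\in C_c^\infty$, as close to $f_0$ as we wish, with the following properties, where $G_*=\mathcal HF_*'$:

- $\int F_*=1$, $F_*>0$ on $[-\ell,\ell]$, and $F_*$ is monotone on each complementary half-line;
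- $F_*'=0$ near $c_j$, $G_*(c_j)=k_j^2$, and $G_*'(c_j)\ne0$;
- $|G_*|\le\frac14$ for $|\sigma|\ge \ell-1$.

Take $\delta$ so small that $I_*,\bar I_1,\dots,\bar I_N$ are disjoint and that, on $\bar I_j$, we have $F_*'=0$, $|G_*-k_j^2|\le\frac14$ and $G_*'\ne0$. By the Borel–Cantelli lemma, we can also arrange that for some $\gamma_1>0$,

$$\operatorname{dist}(\sigma_n,\partial I)\ge\gamma_1|n|^{-N-1}\qquad(n\in\Lambda). \tag{3}$$

**Step 2: the gaps.** Fix $\tau>\max(\tau_0,4N+3)$ with $\tau(1-(s-1)p)>N$. Let

$$O=\bigcup_{\sigma_n\notin I}\big(\sigma_n-\gamma|n|^{-\tau},\ \sigma_n+\gamma|n|^{-\tau}\big).$$

In the rest of the proof, $o(1)$ refers to $\gamma\to0$. By (3), $O\cap I=\emptyset$ for small $\gamma$. For indicator functions, the $p$-th power of the Gagliardo norm is subadditive under unions. Hence

$$\|1_O\|_{W^{s-1,p}}^p\le C\sum_n(\gamma|n|^{-\tau})^{1-(s-1)p}=o(1). \tag{4}$$

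Cutting off $F_*'$ sharply on $O$ would make its Hilbert transform unbounded. We use a cutoff built from an analytic function instead. For $\operatorname{Im}z>0$, let

$$b(z)=\int_O\frac{dt}{t-z},\qquad \mathfrak b=e^{b}.$$

The function $b$ belongs to the Hardy space $H^2$, and $0\le\operatorname{Im}b<\pi$. Thus $\mathfrak b$ takes values in the closed upper half-plane. Its boundary values are $-\exp(\mathcal H1_O)$ on $O$ and $\exp(\mathcal H1_O)$ a.e. elsewhere. It extends analytically across $O\cup I$. By (3),

$$\|b\|_{C^2(I)}\le C\gamma\sum_n|n|^{3(N+1)-\tau}=o(1). \tag{5}$$

For real $\varphi\in C_c^\infty(0,\infty)$, put $g_\varphi=\varphi\circ\mathfrak b-\varphi(1)$ on $\mathbb R$. Since $\varphi\circ\mathfrak b=(1-1_O)\varphi(\exp\mathcal H1_O)$, the function $g_\varphi$ is a Lipschitz function of $(1_O,\mathcal H1_O)$ that vanishes at the origin. By (4) and the boundedness of $\mathcal H$,

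$$g_\varphi=o(1)\quad\text{in }L^2\cap W^{s-1,p}. \tag{6}$$

The Cauchy integral $\Psi(z)=\int\varphi(t)(t-z)^{-1}dt$ is bounded and Lipschitz on the upper half-plane, with boundary values $\mathcal H\varphi+i\pi\varphi$. Therefore $|\Psi(\mathfrak b)-\Psi(1)|\le C|b|$, so $\Psi(\mathfrak b)-\Psi(1)$ belongs to the Hardy space. Its imaginary part on $\mathbb R$ is $\pi g_\varphi$. It follows that

$$\mathcal Hg_\varphi=(\mathcal H\varphi)\circ\mathfrak b-\mathcal H\varphi(1).$$

For fixed $\zeta\in C_c^\infty(\mathbb R)$, we deduce that on $O\cup I$,

$$\mathcal H(\zeta\,\varphi\circ\mathfrak b)=\varphi(1)\mathcal H\zeta+\zeta\,\big((\mathcal H\varphi)\circ\mathfrak b-\mathcal H\varphi(1)\big)+o(1). \tag{7}$$

The error term is $\int\frac{\zeta(c)-\zeta(\sigma)}{c-\sigma}g_\varphi(c)\,dc$. It is $o(1)$ in $C^2(\mathbb R)$, by (6) and Cauchy–Schwarz.

**Step 3: the profile.** For small $\eta>0$, let

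$$\varphi_0(1+\eta y)=\chi_0(y),\qquad \varphi_1(1+\eta y)=\chi_1(y)/y .$$

Near $1$ we have $\varphi_0=1$ and $\varphi_1=0$. Also $\mathcal H\varphi_0(1)=0$, $\mathcal H\varphi_1(1)=1$, and $|\mathcal H\varphi_i|\le C\eta$ on $(-\infty,0]$.

Take $\chi\in C_c^\infty(-\ell,\ell)$ with $0\le\chi\le1$ and $\chi=1$ on $[1-\ell,\ell-1]$. Define

$$F_\lambda'=(F_*'+\zeta_\lambda)\,\varphi_0\circ\mathfrak b+\chi G_*\,\varphi_1\circ\mathfrak b,\qquad F_\lambda(v)=\int_{-\infty}^vF_\lambda' .$$

Here $\zeta_\lambda$ lies in a fixed $(N+2)$-dimensional subspace of $C_c^\infty(I_*)$ on which the functionals $\int g$, $\int cg$ and $\int g/(c-c_j)$ are independent. We determine $\zeta_\lambda$ by imposing $\int F'_\lambda=0$ and (c). By (5)–(7), this linear system is invertible for small $\gamma$. Its solution is affine in $\lambda$, and $\zeta_0=o(1)$.

The function $F_\lambda'$ vanishes on $O$, where $\mathfrak b<0$. It also vanishes on $I$, by (5). Let $K$ be the support of Lebesgue measure restricted to $[-\ell',\ell']\setminus(O\cup I)$, where $\operatorname{supp}F_*\subset[-\ell',\ell']$. This set is perfect, and (a) follows from (2), (3) and the definition of $O$.

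By (6), $F_0\to F_*$ uniformly and in $\|\cdot\|_*$. Thus $F_\lambda>0$ on $[-\ell,\ell]$ for small $\gamma$ and $\lambda$. Outside this interval $F_\lambda'$ is a nonnegative multiple of $F_*'$, and $F_\lambda$ has compact support. This proves (b).

Formula (7) shows that $G_\lambda$ is bounded on $O\cup I$, a set that contains every $\sigma_n$. It also gives

$$G_0=G_*+F_*'\,(\mathcal H\varphi_0)\circ\mathfrak b+\chi G_*\big((\mathcal H\varphi_1)\circ\mathfrak b-1\big)+o(1).$$

On $O$, this differs from $(1-\chi)G_*$ by at most $C\eta+o(1)$. On $I$, it tends to $G_*$ in $C^2$, by (5). Choosing first $\eta$ and then $\gamma$ small gives (d) and (e). ∎

From now on $K$ and $F_\lambda$ are fixed, and $\mu_\lambda(dc)=-F_\lambda'(c)\,dc$.

## 4. The level sets

Let $\mathcal X$ be the space of families $u=(u_c)_{c\in K}$ in $C^\infty(\mathbb T^N)$ whose divided differences in $c$ of orders $0,1,2$ are bounded in every $H^r$. Let $\|u\|_r$ be the sum of these three bounds. Dyadic Fourier decomposition shows that $\mathcal X$ is a tame Fréchet space.

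By Proposition 2(a), $D_c^{-1}$ is tame on $\mathcal X$. Products, reciprocals, composition and inversion near the identity, performed for each $c$, are also smooth tame on $\mathcal X$. Indeed, their usual tame estimates are uniform in $c$, and the divided differences of $c\mapsto\mathcal P(u_c)$ are integrals of $D\mathcal P$ and $D^2\mathcal P$ applied to those of $u$.

For small $u\in\mathcal X$, define

$$\Phi_c(\theta)=\theta+ku_c(\theta),\qquad \Phi_c^{-1}(\theta)=\theta+kw_c(\theta),\qquad J_c=\det D\Phi_c=1+\partial_xu_c,$$

$$C_ch=h\circ\Phi_c,\qquad U_ch=J_c\,C_ch .$$

We often omit the index $c$. Then

$$U^*=C^{-1},\qquad \partial_xC=U\partial_x,\qquad U^{-1}1=1+\partial_xw,\qquad\langle Uh\rangle=\langle h\rangle. \tag{8}$$

Both $C$ and $U$ commute with multiplication by functions of time.

**Lemma 3.** For small mean-zero $E\in C^\infty(\mathbb T^N)$, there is a locally unique mean-zero $u=u[E]\in\mathcal X$ with $D_c^2u_c=E\circ\Phi_c$ for all $c\in K$. The map $E\mapsto u[E]$ is smooth tame and commutes with translations. It sends $0$ to $0$ and odd functions to odd families.

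*Proof.* Let $\mathcal P(u)=C^{-1}D^2u$. Its mean is $[(1+\partial_xu)D^2u]=0$, because $\partial_xD^2$ is skew. Differentiating $C\mathcal P(u)=D^2u$ in $x$ and in $u$ gives the classical factorization of Lagrangian KAM theory (see [SZ]):

$$U\,\mathcal P'(u)\dot u=J\,D^2\dot u-\dot u\,D^2J=D\big(J^2D(\dot u/J)\big).$$

For mean-zero $g$, the unique mean-zero solution of $\mathcal P'(u)\dot u=g$ is therefore

$$\dot u=J\Big(D^{-1}\big(J^{-2}(D^{-1}Ug+m)\big)+m'\Big).$$

The constant $m$ makes the argument of the outer $D^{-1}$ have mean zero, and $m'$ makes $[\dot u]=0$. This formula is smooth tame, so (NM1) applies on the mean-zero subspace of $\mathcal X$. Apply the local inverse to the constant family $E$. The symmetries follow from local uniqueness. ∎

Put $V_c[E]=C_c^{-1}(c+D_cu_c)$. The chain rule gives

$$D_cC_c=C_c(\partial_t+V_c\partial_x),\qquad D_cU_cg=U_c\big(\partial_tg+\partial_x(V_cg)\big).$$

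The first identity yields

$$\partial_tV_c+V_c\,\partial_xV_c=E. \tag{9}$$

So the graph $v=V_c$ is transported by the particle flow. If $E$ is odd, then $V_c$ is even. Linearizing (9) and using the second identity gives

$$V_c'[E]h=U_c^{-1}\big(D_c^{-1}U_ch+m_c(h)\big),\qquad m_c(h):=\big[V_c'[E]h\big]. \tag{10}$$

**Lemma 4.** Let $E\in\mathcal E$ and $\lambda$ be small, and suppose that

$$E=\partial_x^{-1}\!\int V_c[E]\,\mu_\lambda(dc),\qquad \int\big[V_c[E]\big]\,\mu_\lambda(dc)=1. \tag{11}$$

Then $E$ and

$$\mathbf f(\theta,v)=\int 1_{\{v<V_c(\theta)\}}\,\mu_\lambda(dc)$$

give a solution of (1). The function $\mathbf f$ is nonnegative, Lipschitz and compactly supported. As $(E,\lambda)\to0$, we have $\sup_t\|f(t)-F_0\|_*\to0$.

*Proof.* By (9), each indicator function solves the Vlasov equation weakly, and hence so does $f$. Since $\int\mu_\lambda=0$, the density is $\int\mathbf f\,dv=\int V_c\,\mu_\lambda(dc)$. Averaging (9) in $x$ gives $\partial_t\langle V_c\rangle=0$, so $\langle V_c\rangle=[V_c]$ by (2). Thus (11) gives Poisson's equation.

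Since $K$ is perfect, the bound on second divided differences shows that $c\mapsto V_c-c$ has a derivative at each point of $K$, with a uniformly quadratic Taylor remainder. Extend it to the bounded gaps of $K$ by cubic Hermite interpolation. Extend it to the two unbounded gaps by affine functions multiplied by a cutoff. The resulting function $V(\theta,c)$ satisfies $V-c\to0$ in $W^{2,\infty}(\mathbb T^N\times\mathbb R)$ as $E\to0$.

In particular, $V$ is increasing and bi-Lipschitz in $c$, and

$$\mathbf f(\theta,V(\theta,c))=F_\lambda(c).$$

This gives nonnegativity, Lipschitz continuity and compact support.

It also shows that $f(t)$ is $F_\lambda$ composed with a diffeomorphism of $\mathbb T\times\mathbb R$ that tends to the identity in $W^{2,\infty}$, uniformly in $t$. The corresponding composition operators are uniformly bounded on $W^{1,p}$ and $W^{2,p}$, hence on $W^{s,p}$. They converge to the identity on $C_c^\infty$, hence strongly on $W^{s,p}$. Since the supports are uniformly bounded, the last claim follows. ∎

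### The equation to be solved

Write $E=\varepsilon\psi$ with $\psi\in\mathcal E$, and put $q=(\varepsilon,\psi,\lambda)$. Define $\mathcal A=(\mathcal A_1,\mathcal A_2)$ by

$$\mathcal A_1(q)=\psi-\varepsilon^{-1}\partial_x^{-1}\!\int V_c[\varepsilon\psi]\,\mu_\lambda(dc),\qquad \mathcal A_2(q)=\int\big[V_c[\varepsilon\psi]\big]\,\mu_\lambda(dc)-1 .$$

Since $V_c[0]=c$, Taylor's formula shows that $\mathcal A$ is smooth tame across $\varepsilon=0$. At $\varepsilon=0$, the map $\psi\mapsto\mathcal A_1$ is the Fourier multiplier $1-G_\lambda(\sigma_n)/\kappa_n^2$. Put

$$Y_j=\sin\theta_j,\qquad \psi_0=\sum_ja_jY_j,\qquad q_0=(0,\psi_0,0).$$

Proposition 2(c) gives

$$\mathcal A(0,\psi_0,\lambda)=\Big(\sum_{j=1}^N\lambda_ja_jY_j,\ \lambda_0\Big). \tag{12}$$

In particular, $\mathcal A(q_0)=0$.

Let $R_c=D_c^{-1}\partial_x^{-1}$, which is a symmetric operator. By (8) and (10), the derivative of $\mathcal A_1$ in $\psi$ is $L+S$, where

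$$Lh=h-\Pi\int U_c^*R_cU_ch\;\mu_\lambda(dc),\qquad Sh=-\Pi\int m_c(h)\,w_c\;\mu_\lambda(dc). \tag{13}$$

The operator $L$ is symmetric on $\mathcal E$. The operator $S$ is smoothing and vanishes at $\varepsilon=0$.

## 5. Averaging over the level sets

For each $c$, the operator $D_c^{-1}$ loses derivatives. We now show that the integral in (13) does not. For a signed measure $\mu$ on $K$, set

$$\|\mu\|_\sharp=|\mu|(K)+\sup_{n\in\Lambda}\Big|\int\frac{\mu(dc)}{c-\sigma_n}\Big| .$$

By Proposition 2(d), $\lambda\mapsto\mu_\lambda$ is a continuous affine map for this norm. Let $r_1=2N+3$.

**Lemma 5.** Let $w\in\mathcal X$ be real with $\|w\|_{r_1}$ small, and let $b,b'\in\mathcal X$ be complex-valued. For $h,g\in L^2(\mathbb T^N)$, put

$$h_n(c)=\big(b'_ch,\ e^{i(n\cdot\theta+\kappa_nw_c)}\big),\qquad g_n(c)=\big(b_cg,\ e^{i(n\cdot\theta+\kappa_nw_c)}\big).$$

Then

$$\sum_{n\in\Lambda}\Big|\int\frac{h_n(c)\overline{g_n(c)}}{\kappa_nc-\omega\cdot n}\,\mu(dc)\Big|\le C\|\mu\|_\sharp\|b\|_{r_1}\|b'\|_{r_1}\|h\|_0\|g\|_0 .$$

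*Proof.* Normalize $\|\mu\|_\sharp=\|b\|_{r_1}=\|b'\|_{r_1}=1$. Let

$$K_n=\{c\in K:|\kappa_nc-\omega\cdot n|\le1\}.$$

For fixed $c$, a change of variables and Parseval's identity give $\sum_n|h_n(c)|^2\le C\|h\|_0^2$, and likewise for $g$. This bounds the total contribution of the sets $K\setminus K_n$.

Now consider those $n$ with $K_n\ne\emptyset$. Let $c^n\in K_n$ be a point of $K$ nearest to $\sigma_n$. Then

$$|\kappa_n||c-c^n|\le2|\kappa_nc-\omega\cdot n|\le2\qquad(c\in K_n). \tag{14}$$

Put $\phi_n=n\cdot\theta+\kappa_nw_{c^n}$. For $n\ne n'$,

$$|\kappa_{n'}(c^n-c^{n'})|\le|\kappa_n-\kappa_{n'}||c^n|+|\omega\cdot(n-n')|+2\le C|n-n'|.$$

Since $w_c$ is Lipschitz in $c$, it follows that

$$\|\phi_n-\phi_{n'}-(n-n')\cdot\theta\|_{C^{N+2}}\le C\|w\|_{r_1}|n-n'| .$$

In particular, $|\nabla(\phi_n-\phi_{n'})|\ge|n-n'|/2$.

Let $(A_n)$ be any bounded family in $C^{N+1}(\mathbb T^N)$. Integrating by parts $N+1$ times gives

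$$|(A_ne^{i\phi_n},A_{n'}e^{i\phi_{n'}})|\le C(1+|n-n'|)^{-N-1}.$$

By Schur's test this Gram matrix is bounded on $\ell^2$. Hence

$$\sum_n|(h,A_ne^{i\phi_n})|^2\le C\|h\|_0^2. \tag{15}$$

For $c\in K_n$, both $h_n(c)$ and $\dfrac{h_n(c)-h_n(c^n)}{\kappa_n(c-c^n)}$ have the form $(h,Ae^{i\phi_n})$, with $A$ uniformly bounded in $C^{N+1}$. This follows from (14), the bound $|\kappa_n|\ge1$, and the Lipschitz dependence of $b'$ and $w$ on $c$.

Let $h_n^*$ be the supremum over $c\in K_n$ of the moduli of these two quantities. Choosing a near-maximizer for each $n$ in (15) gives $\sum_n (h_n^*)^2\le C\|h\|_0^2$. Define $g_n^*$ in the same way.

By (14), replacing $h_n(c)\overline{g_n(c)}$ by its value at $c^n$ changes the integral over $K_n$ by at most $4h_n^*g_n^*$. Finally,

$$\Big|\int_{K_n}\frac{\mu(dc)}{\kappa_nc-\omega\cdot n}\Big|\le\frac1{|\kappa_n|}\Big|\int\frac{\mu(dc)}{c-\sigma_n}\Big|+|\mu|(K)\le1 .$$

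So the integral over $K_n$ is at most $5h_n^*g_n^*$ in modulus. Cauchy–Schwarz completes the proof. ∎

We next consider families $T(q)$ of linear operators, for $q$ near $q_0$. They act between subspaces of $C^\infty(\mathbb T^N)$ defined by Fourier support, or between finite products of such spaces. Put $\|q\|_r=|\varepsilon|+\|\psi\|_r+|\lambda|$.

Call $T$ **admissible** if:

- $(q,h)\mapsto T(q)h$ is smooth tame;
- $T(q)\to T(q_0)$ in the $L^2$ operator norm as $q\to q_0$;
- for some $d$, on a fixed neighbourhood of $q_0$, both $T$ and the commutators $[\partial_j,T]$ satisfy estimates of the form

$$\|Th\|_r\le C_r\big(\|h\|_r+\|q\|_{r+d}\|h\|_0\big)\qquad(r=0,1,2,\dots). \tag{16}$$

We always shrink the neighbourhood so that $\|q\|_d$ is bounded. Sums and products of admissible families are admissible. So are fixed bounded Fourier multipliers, and multiplication by a function that depends smoothly and tamely on $q$. We will use the interpolation inequality

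$$\|q\|_{d+i}\|h\|_{r-i}\le C_r\big(\|h\|_r+\|q\|_{d+r}\|h\|_0\big)\qquad(0\le i\le r). \tag{17}$$

**Lemma 6.** Let $b,b'\in\mathcal X$ depend smoothly and tamely on $q$. Then the family

$$h\mapsto\int b_c\,C_c^{-1}R_cC_c(b_c'h)\,\mu_\lambda(dc)$$

is admissible.

*Proof.* For $\iota=0,1$, put

$$\mathcal R^\iota=C^{-1}D^{-1}\partial_x^{-\iota}\Pi C,\qquad T^\iota h=\int b\,\mathcal R^\iota(b'h)\,\mu_\lambda(dc).$$

The family in the lemma is $T^1$. Both $T^0$ and $T^1$ are compositions of smooth tame maps.

*The $L^2$ bound and continuity.* For smooth $h,g$, expand $(T^\iota h,g)$ in Fourier series and change variables. The result is the sum of the integrals in Lemma 5, with $b'$ replaced by $b'(1+\partial_xw)$ and with the $n$-th term multiplied by $-i(i\kappa_n)^{-\iota}$. Thus

$$\|T^\iota\|_{L^2\to L^2}\le C\|b\|_{r_1}\|b'\|_{r_1}. \tag{18}$$

For $\iota=1$, the terms with $|\kappa_n|>\kappa_*$ contribute $O(1/\kappa_*)$, uniformly in $q$. For each of the finitely many remaining values $\kappa$ of $\kappa_n$, absorb $e^{-i\kappa w}$ into the two amplitudes. Lemma 5 with $w=0$ shows that this part depends continuously on the amplitudes and on the measure. Hence $T^1$ is norm continuous at $q_0$.

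*Estimate (16).* The vector fields $\tilde\partial_j=C^{-1}\partial_jC$ and $\tilde\partial_x=C^{-1}\partial_xC$ commute with $\mathcal R^\iota$. They satisfy $\partial_j=\tilde\partial_j+(\partial_jw)\tilde\partial_x$. Therefore

$$\partial_j\mathcal R^\iota=\mathcal R^\iota\tilde\partial_j+(\partial_jw)\,\mathcal R^\iota\tilde\partial_x .$$

By induction, a derivative of order $r$ of $T^\iota h$ is a finite sum of operators of the same type applied to derivatives of $h$ of order $r-i$, with $0\le i\le r$. The two amplitudes of such a term are products of $b$, $b'$, $\nabla w$ and coefficients of the $\tilde\partial_j$, carrying at most $i$ derivatives in total.

By (18) and interpolation, the $L^2$ norm of that term is at most $C_r(1+\|q\|_{d+i})\|h\|_{r-i}$. Now (17) gives (16) for both $T^0$ and $T^1$.

*Commutators.* Write $w_j=\partial_jw$. Since $\tilde\partial_x\mathcal R^1=\mathcal R^1\tilde\partial_x=\mathcal R^0$,

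$$[\partial_j,\mathcal R^1]h=w_j\mathcal R^0h-\mathcal R^0(w_jh)+\mathcal R^1\big((\tilde\partial_xw_j)h\big).$$

So $[\partial_j,T^1]$ is a sum of operators of types $T^0$ and $T^1$, and it satisfies (16). ∎

**Lemma 7.** Suppose $T$ is admissible and $T(q_0)$ is invertible on every $H^r$. Then $T(q)$ is invertible near $q_0$, and its inverse is smooth tame.

*Proof.* Near $q_0$ we have $\|h\|_0\le C\|Th\|_0$. Commute $r$ derivatives through $T$ one at a time. Applying (16) to the commutators and then using (17) gives

$$\|h\|_r\le C_r\big(\|Th\|_r+\|h\|_{r-1}+\|q\|_{r+d}\|h\|_0\big).$$

By induction on $r$,

$$\|h\|_r\le C_r\big(\|Th\|_r+\|q\|_{r+d}\|Th\|_0\big)$$

on a neighbourhood independent of $r$.

The same estimate holds uniformly for convex combinations of $T(q_0)$ and $T(q)$. The method of continuity therefore gives invertibility on every $H^r$, with a tame bound. The identity

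$$T(q)^{-1}-T(q')^{-1}=T(q)^{-1}\big(T(q')-T(q)\big)T(q')^{-1}$$

then gives continuity, smoothness, and tameness of all derivatives. ∎

## 6. The approximate inverse

From now on $\psi$ is odd. Then $\mathcal A_1$ is odd, and the operators $C$, $U$, $R$ and $L$ preserve parity.

**Proposition 8.** The map $\mathcal A:\mathbb R\times(\mathcal E_{\rm odd}\times\mathbb R^{N+1})\to\mathcal E_{\rm odd}\times\mathbb R$ satisfies the hypotheses of (NM2) near $q_0$.

### 6.1. Identities from translation invariance

Put $Z_j=a_j^{-1}\partial_j\psi$. This function is even, and it equals $\cos\theta_j$ at $q_0$.

The mean of $V_c$ is unchanged when $E$ is translated. Hence $m_c(Z_j)=0$ for $\varepsilon\neq0$, and so $SZ_j=0$ for all $\varepsilon$. Since $\mathcal A_1$ commutes with translations,

$$LZ_j=a_j^{-1}\partial_j\mathcal A_1 . \tag{19}$$

Let $z_j=D_c^{-1}U_cZ_j\in\mathcal X$, which is odd. For a function of time $\beta$ and for $h\in\mathcal E$, define

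$$B_j\beta=\Pi\int U^*R(\beta z_j)\,\mu_\lambda(dc),\qquad B_j^*h=\int\langle z_j\,RUh\rangle\,\mu_\lambda(dc),$$

$$\Gamma_{ij}\beta=-\int\langle z_i\,R(\beta z_j)\rangle\,\mu_\lambda(dc),\qquad W_{ij}=B_i^*Z_j .$$

The operator $B_j^*$ is the adjoint of $B_j$. By Lemma 6, the families $L$, $B_j$, $B_j^*$ and $\Gamma_{ij}$ are admissible. To put them in the form of that lemma, use $\beta z=C(\beta\,C^{-1}z)$ and $\langle zg\rangle=\langle(U^{-1}z)(C^{-1}g)\rangle$.

If $\alpha$ is a function of time and $g\in\mathcal E$, then

$$R(\alpha g)=\alpha Rg-R\big((\partial_t\alpha)D^{-1}g\big),$$

as one checks by applying $\partial_xD$. Taking $g=UZ_j$ gives

$$L(\alpha Z_j)=\alpha LZ_j+B_j\partial_t\alpha,\qquad B_i^*(\alpha Z_j)=\alpha W_{ij}+\Gamma_{ij}\partial_t\alpha. \tag{20}$$

Since $L$ is symmetric, the adjoint of the first identity is

$$\langle Z_iLh\rangle=\langle h\,LZ_i\rangle-\partial_tB_i^*h. \tag{21}$$

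The function $W_{ij}$ is odd, so it has mean zero. Taking $h=Z_j$ in (21) gives

$$W_{ij}=\partial_t^{-1}\langle Z_jLZ_i-Z_iLZ_j\rangle. \tag{22}$$

By (19) and (22), both $LZ_j$ and $W_{ij}$ are smooth tame linear expressions in $\mathcal A_1$.

### 6.2. An operator without small divisors

Let

$$M=\{m\in\mathbb Z^N:\kappa_m=0,\ |\omega\cdot m|<\delta\},$$

and let $P$ be the Fourier projection onto $M$. Let $e_j$ be the standard basis vectors of $\mathbb Z^N$. The set $\pm e_j+M$ consists exactly of those $n$ with $\kappa_n=\pm k_j$ and $\sigma_n\in I_j$. These $2N$ sets are therefore disjoint. Let $P_\perp$ be the Fourier projection onto the rest of $\Lambda$, and put

$$\mathcal W=(PC^\infty)^N\times(PC^\infty)^N\times P_\perp C^\infty .$$

Define $\Theta:\mathcal E\to\mathcal W$ by

$$\Theta g=\big((P(Z_ig))_i,\ (P(Y_ig))_i,\ P_\perp g\big).$$

This family is admissible. At $q_0$, its inverse is

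$$(\beta,\zeta,\eta_\perp)\mapsto2\sum_j(\beta_j\cos\theta_j+\zeta_j\sin\theta_j)+\eta_\perp .$$

By Lemma 7, $\Theta^{-1}$ is smooth tame near $q_0$.

For $(\beta,\zeta,\eta_\perp)\in\mathcal W$, put

$$\eta=\sum_j\zeta_jY_j+\eta_\perp,\qquad \Xi=\sum_jB_j\beta_j+L\eta .$$

Define an admissible family $\mathcal M:\mathcal W\to\mathcal W$ by

$$\mathcal M(\beta,\zeta,\eta_\perp)=\Big(\Big(P\big(\textstyle\sum_j\Gamma_{ij}\beta_j+B_i^*\eta\big)\Big)_i,\ \big(P(Y_i\Xi)\big)_i,\ P_\perp\Xi\Big).$$

**Lemma 9.** $\mathcal M$ has a smooth tame inverse near $q_0$.

*Proof.* By Lemma 7, it suffices to invert $\mathcal M(q_0)$ on every $H^r$. At $q_0$ we have $U=1$. Because the sets $\pm e_j+M$ are disjoint, $\mathcal M(q_0)$ splits into a block on the range of $P_\perp$ and one $2\times2$ block for each $j$ and each $m\in M$.

The first block is the multiplier $1-G_0(\sigma_n)/\kappa_n^2$. On its modes, Proposition 2(d) and (e) give $|\kappa_n^2-G_0(\sigma_n)|\ge\frac12$. Since $G_0(\sigma_n)$ is bounded, the multiplier is bounded and bounded away from zero.

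Now fix $j$ and $m$. Put $\nu=\omega\cdot m$ and $\xi=k_jc-\omega_j$. Then

$$z_j=\frac{\sin\theta_j}{\xi},\qquad R_c\,e^{i(m\pm e_j)\cdot\theta}=-\frac{e^{i(m\pm e_j)\cdot\theta}}{k_j(\xi\mp\nu)} .$$

Define

$$\Delta_j(\nu)=\int\frac{\mu_0(dc)}{k_j\,\xi(\xi-\nu)}=\frac{1-k_j^{-2}G_0(c_j+\nu/k_j)}{\nu}.$$

The second equality uses $G_0(c_j)=k_j^2$. By Proposition 2(e), $\Delta_j$ is Lipschitz and bounded away from zero on $(-\delta,\delta)$.

With $\Delta_\pm=\Delta_j(\pm\nu)$, substitution gives

$$B_je^{im\cdot\theta}=\tfrac i2\big(\Delta_+e^{i\theta_j}-\Delta_-e^{-i\theta_j}\big)e^{im\cdot\theta}. \tag{23}$$

In the same way, the block acting on the $m$-th Fourier coefficients of $(\beta_j,\zeta_j)$ is

$$\frac14\begin{pmatrix}(\Delta_+-\Delta_-)/\nu&-(\Delta_++\Delta_-)\\ -(\Delta_++\Delta_-)&\nu(\Delta_+-\Delta_-)\end{pmatrix}.$$

At $\nu=0$ the quotient is read as its limit. The entries are uniformly bounded, and the determinant is $-\Delta_+\Delta_-/4$. So the inverses of these blocks are uniformly bounded. ∎

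Call an element of $\mathcal W$ *reversible* if its three components are respectively even, even and odd. The operator $\mathcal M$ preserves this parity class and the opposite one. Hence so does $\mathcal M^{-1}$.

### 6.3. Proof of Proposition 8

Let $\mathbf g=(g,g_0)\in\mathcal E_{\rm odd}\times\mathbb R$. The function $P(Z_ig)$ is odd, so it has mean zero. Define the reversible element

$$(\beta,\zeta,\eta_\perp)=\mathcal M^{-1}\Big(\big(-\partial_t^{-1}P(Z_ig)\big)_i,\ \big(P(Y_ig)\big)_i,\ P_\perp g\Big).$$

Then put

$$\alpha_j=\partial_t^{-1}\beta_j,\qquad h=\sum_j\alpha_jZ_j+\eta,\qquad \dot\lambda_0=g_0,\qquad \dot\lambda_j=-\frac{\Delta_j(0)}{a_j}[\beta_j].$$

The function $h$ belongs to $\mathcal E_{\rm odd}$. The map $\mathcal V_0(q)\mathbf g=(h,\dot\lambda)$ is smooth tame.

Since $\partial_t\alpha_j=\beta_j-[\beta_j]$, the identities (20) give

$$Lh=\Xi-\sum_j[\beta_j]B_j1+\sum_j\alpha_jLZ_j,$$

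$$B_i^*h=\sum_j\Gamma_{ij}\beta_j+B_i^*\eta-\sum_j[\beta_j]\Gamma_{ij}1+\sum_j\alpha_jW_{ij}.$$

Compute the first component of $\Theta Lh$ from (21) and the second of these formulas. Compute its other two components from the first formula. By the choice of $(\beta,\zeta,\eta_\perp)$,

$$Lh=g+\sum_j[\beta_j]\Upsilon_j+Q, \tag{24}$$

where

$$\Theta\Upsilon_j=\Big((\partial_tP\Gamma_{ij}1)_i,\ -(P(Y_iB_j1))_i,\ -P_\perp B_j1\Big),$$

$$\Theta Q=\Big(\big(P(hLZ_i)-\partial_tP\textstyle\sum_j\alpha_jW_{ij}\big)_i,\ \big(P(Y_i\sum_j\alpha_jLZ_j)\big)_i,\ P_\perp\sum_j\alpha_jLZ_j\Big).$$

Both triples have parities (odd, even, odd), so $\Upsilon_j$ and $Q$ are odd. Substituting (19) and (22) shows that

$$(Q,0)=\mathcal Q_0(q)\{\mathcal A(q),\mathbf g\}$$

for a smooth tame bilinear family $\mathcal Q_0$.

At $q_0$, the function $P\Gamma_{ij}1$ is constant, and (23) gives $B_j1=-\Delta_j(0)Y_j$. Hence $\Upsilon_j(q_0)=\Delta_j(0)Y_j$. By (12),

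$$\partial_\lambda\mathcal A(q_0)\dot\lambda=\Big(-\sum_j[\beta_j]\Upsilon_j(q_0),\ g_0\Big).$$

Combining this with (13) and (24) gives

$$D_{(\psi,\lambda)}\mathcal A\;\mathcal V_0\mathbf g=\mathbf g+\mathcal K\mathbf g+\mathcal Q_0\{\mathcal A,\mathbf g\},$$

where

$$\mathcal K\mathbf g=\Big(Sh+\sum_j[\beta_j]\big(\Upsilon_j(q)-\Upsilon_j(q_0)\big),\ \ \varepsilon\!\int m_c(h)\,\mu_\lambda(dc)\Big)+\big(\partial_\lambda\mathcal A(q)-\partial_\lambda\mathcal A(q_0)\big)\dot\lambda .$$

The family $\mathcal K$ is smooth tame. It depends on $\mathbf g$ only through the scalars $m_c(h)$, $[\beta_j]$ and $\dot\lambda_j$. For some fixed $d$, these are bounded by $C\|\mathbf g\|_d$, uniformly in $c\in K$ and in $q$ near $q_0$. Each is multiplied by a smooth tame function of $q$ that vanishes at $q_0$. Therefore

$$\|\mathcal K\mathbf g\|_r\le C_r(1+\|q\|_{r+d'})\|\mathbf g\|_d\quad\text{for all }r,\qquad \lim_{q\to q_0}\|\mathcal K(q)\|_{H^d\to H^d}=0 .$$

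So $1+\mathcal K$ is invertible on $H^d$ near $q_0$. The identity $(1+\mathcal K)^{-1}=1-\mathcal K(1+\mathcal K)^{-1}$ gives tame bounds in every norm. Smooth tameness follows as in Lemma 7. The families

$$\mathcal V=\mathcal V_0(1+\mathcal K)^{-1},\qquad \mathcal Q\{\cdot,\mathbf g\}=\mathcal Q_0\{\cdot,(1+\mathcal K)^{-1}\mathbf g\}$$

satisfy the identity required in (NM2). ∎

## 7. Proof of Theorem 1

By Proposition 8 and (NM2), there is a smooth curve $(\psi(\varepsilon),\lambda(\varepsilon))$ through $(\psi_0,0)$ with

$$\mathcal A(\varepsilon,\psi(\varepsilon),\lambda(\varepsilon))=0 .$$

Set $\mathbf E=\varepsilon\psi(\varepsilon)$. Then $\mathbf E=\varepsilon\psi_0+O(\varepsilon^2)$ in every $C^r$ norm, which is property 2.

The pair $(\mathbf E,\lambda(\varepsilon))$ satisfies (11). Lemma 4 therefore gives a solution of (1) with property 1, and

$$\sup_t\|f(t)-F_0\|_*\to0\qquad(\varepsilon\to0).$$

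Since $\|F_0-f_0\|_*<\epsilon_*/2$ by Proposition 2(b), property 3 holds for all small $\varepsilon$. ∎

## References

[BCP] M. Brunetti, F. Califano, F. Pegoraro, *Asymptotic evolution of nonlinear Landau damping*, Phys. Rev. E 62 (2000), 4109–4114.

[BD] M. Buchanan, J. Dorning, *Superposition of nonlinear plasma waves*, Phys. Rev. Lett. 70 (1993), 3732–3735.

[BGK] I. Bernstein, J. Greene, M. Kruskal, *Exact nonlinear plasma oscillations*, Phys. Rev. 108 (1957), 546–550.

[CCG] A. Castro, D. Córdoba, J. Gómez-Serrano, *Global smooth solutions for the inviscid SQG equation*, Mem. Amer. Math. Soc. 266 (2020); arXiv:1603.03325.

[FR] L. Franzoi, E. Roulley, *Quasi-periodic traveling electron layers*, arXiv:2605.25885 (2026).

[G] H. Grad, *Toroidal containment of a plasma*, Phys. Fluids 10 (1967), 137–154.

[GLPS] F. Golse, P.-L. Lions, B. Perthame, R. Sentis, *Regularity of the moments of the solution of a transport equation*, J. Funct. Anal. 76 (1988), 110–125.

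[H] R. Hamilton, *The inverse function theorem of Nash and Moser*, Bull. Amer. Math. Soc. 7 (1982), 65–222.

[LGJV] R. de la Llave, A. González, À. Jorba, J. Villanueva, *KAM theory without action-angle variables*, Nonlinearity 18 (2005), 855–895.

[LZ] Z. Lin, C. Zeng, *Small BGK waves and nonlinear Landau damping*, Comm. Math. Phys. 306 (2011), 291–331; arXiv:1003.3005.

[M] G. Manfredi, *Long-time behavior of nonlinear Landau damping*, Phys. Rev. Lett. 79 (1997), 2815–2818.

[MV] C. Mouhot, C. Villani, *On Landau damping*, Acta Math. 207 (2011), 29–201.

[SZ] D. Salamon, E. Zehnder, *KAM theory in configuration space*, Comment. Math. Helv. 64 (1989), 84–132.
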